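\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\cu}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cu}{\operatorname{Cu}}

\title{An isomorphism theorem for simple nuclear\\ \CA s with stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When are two simple nuclear \CA s isomorphic, if they are not assumed to absorb the Jiang--Su algebra? We attach to a separable simple \CA\ $A$ with stable rank one a completion $\wh A$, formed by regarding elements of small Cuntz class as small. It has real rank zero, trivial $K_1$ and divisible $K_0$. It is shown that the unital separable simple infinite dimensional nuclear \CA s with stable rank one which satisfy the UCT are classified by $\wh A$, by $(K_0(A),[1_A],K_1(A))$ and by the map $K_0(A)\to K_0(\wh A)$. No comparison property, dimension bound or inductive limit structure is assumed. It follows that the crossed product by any minimal homeomorphism of an infinite compact metric space is approximately subhomogeneous. A family of crossed products with positive mean dimension is also classified by explicit invariants.
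\end{abstract}

\section{Introduction}

Suppose that two simple nuclear \CA s have the same $K$-theory, and that they agree outside of parts which are arbitrarily small in the sense of Cuntz comparison. Must they be isomorphic?

This question underlies the theory of tracial rank. An algebra with tracial rank at most one is locally an interval algebra, apart from a small corner about which one knows very little. The work lies in showing that this corner is governed by $K$-theory. The Basic Homotopy Lemma of H. Lin \cite{Ln1} is proved in this way. It led to the classification theorem of \cite{Ln2}, and eventually to the classification of unital separable simple nuclear ${\cal Z}$-stable \CA s which satisfy the Universal Coefficient Theorem (see \cite{GLN}, \cite{CGSTW} and the references there).

Many natural simple \CA s with stable rank one are not ${\cal Z}$-stable. Among them are the algebras of Villadsen \cite{Vi}, the counterexample of Toms to the Elliott conjecture \cite{To}, and crossed products by minimal homeomorphisms with positive mean dimension \cite{GK}. To our knowledge, the only isomorphism theorems for such algebras concern particular families of inductive limits: those of Elliott, Li and Niu \cite{ELN} and of Elliott and Niu \cite{EN}. Recent results on embeddings into algebras which need not be ${\cal Z}$-stable (\cite{HW}, \cite{ELN2}) still have targets with strict comparison.

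In this paper the question above is answered for all algebras with stable rank one in the UCT class. Say that a bounded sequence $(x_k)$ in $A\otimes\K$ tends to zero if, for every $\ep>0$ and every non-zero $b\in A_+$, one has $(|x_k|-\ep)_+\precsim b$ for all large $k$. Completing the unit ball of $A\otimes \K$ in this topology gives the unit ball of a \CA\ $\wh A$, which we call the \emph{Cuntz completion}. Let $\rho_A: K_0(A)\to K_0(\wh A)$ be the induced map.

The main result is the following (see \ref{MT} and \ref{MTu}).

\medskip
{\it Let $A$ and $B$ be unital separable simple infinite dimensional nuclear \CA s with stable rank one which satisfy the UCT. Then $A\cong B$ if and only if there are an isomorphism of completions $\theta:\wh A\to\wh B$ and group isomorphisms $\kappa_i:K_i(A)\to K_i(B)$, $i=0,1$, such that}
$$
\kappa_0([1_A])=[1_B]\quad\text{\it and}\quad \theta_{*0}\circ\rho_A=\rho_B\circ\kappa_0.
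$$

There is also a stable version, which covers stably projectionless algebras. If $A$ is unital, nuclear and ${\cal Z}$-stable, then $1_A\wh A1_A$ is the uniform tracial completion of $A$ (see \ref{Rtr}), which is determined by the tracial state space \cite{TC}. So $\wh A$ and $\rho_A$ take the place of the traces and of their pairing with $K_0$ in the Elliott invariant. In general $\wh A$ retains much less than $A$. It always has real rank zero, $K_1(\wh A)=0$, and $K_0(\wh A)$ is divisible (\ref{Khat}). It is also unchanged when $A$ is replaced by a large subalgebra with stable rank one (\ref{large}).

The last property allows one to apply the theorem without computing $\wh A$. We obtain the following (see \ref{ASH}).

\medskip
{\it If $h$ is a minimal homeomorphism of an infinite compact metric space $X$, then $C(X)\rtimes_h\Z$ is an inductive limit of recursive subhomogeneous \CA s.}

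\medskip
For minimal diffeomorphisms this goes back to Q. Lin and Phillips \cite{LP}. For mean dimension zero it follows from \cite{EN0} and the classification of ${\cal Z}$-stable algebras. We know of no earlier result in positive mean dimension. We also show that two such crossed products are isomorphic exactly when their orbit breaking subalgebras are (\ref{OB}). Together with \cite{ELN}, this classifies a family of crossed products of the type considered by Giol and Kerr by a supernatural number and a real number (\ref{GKc}).

The completions themselves are not classified here. In particular, we do not decide whether, in stable rank one, the completion can be replaced by the Cuntz semigroup, as the conjecture of Perera and Toms \cite{PT} would predict.

The method of proof is the extension-theoretic one introduced by Schafhauser \cite{Sc1} and developed in \cite{CGSTW}. Section 6 follows the pattern of his $KK$-rigidity theorem \cite{Sc2}. We replace the trace-kernel ideal by the ideal of Cuntz-null sequences, which appears in the work of Fu, Li and Lin \cite{FLL}. The role that homotopy lemmas play in \cite{Ln2} is taken by the uniqueness theorem of Szab\'o \cite{Sz}, who anticipated applications without ${\cal Z}$-stability. Two things which are usually derived from comparison and traces must now be derived from stable rank one alone. One is the $K$-theory of the completion (Section 3). The other is the absorption property of the extensions involved (Section 4).

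\section{Preliminaries and notation}

\begin{NN}
For a \CA\ $B$, let $\widetilde B$ be $B$ with a new unit adjoined, and let $U(1+B)$ be the group of unitaries $u\in\widetilde B$ with $u-1\in B$. Put $B_\infty=\ell^\infty(B)/c_0(B)$, and let $\imath_B:B\to B_\infty$ be the embedding by constant sequences. We call $B$ \emph{admissible} if it is separable, simple, stable and non-elementary, and has stable rank one.
\end{NN}

\begin{NN}\label{Cuntz}
Let $B$ be admissible. For $x\in B$, write $\cu{x}$ for the class of $x^*x$ in the Cuntz semigroup $\Cu(B)$. We use the following standard facts.
\begin{enumerate}
\item[(C1)] $\cu{x+y}\le\cu{x}+\cu{y}$, $\cu{x^*}=\cu{x}$, and $\cu{axb}\le \cu{x}$ for $a,b\in\widetilde B$.
\item[(C2)] If $\|x-y\|<\ep$, then $\cu{(|x|-\ep)_+}\le\cu{y}$.
\item[(C3)] If $x,z\in B_+$ and $z\precsim(x-\dt)_+$, then $z$ is a norm limit of elements $r^*xr$ with $\|r\|^2\le(\|z\|+1)/\dt$.
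\item[(C4)] If $s+t\ll s'+t$ in $\Cu(B)$, then $s\le s'$. This is weak cancellation, which follows from stable rank one \cite{RW}.
\end{enumerate}
Since $B$ is simple and non-elementary, any finitely many non-zero elements of $\Cu(B)$ dominate $2s$ for some $s\ne0$. By separability, we can therefore fix non-zero $s_1,s_2,\ldots\in\Cu(B)$ with $2s_{n+1}\le s_n$, such that every non-zero element of $\Cu(B)$ dominates some $s_n$.
\end{NN}

\begin{df}\label{Dtop}
Let $V_n$ be the set of those $x\in B$ for which there is $y\in B$ with $\|x-y\|<2^{-n}$ and $\cu{y}\le s_n$. By (C1),
\begin{equation}\label{eV}
V_{n+1}+V_{n+1}\subset V_n,\quad V_n^*=V_n\quad\text{and}\quad aV_nb\subset V_n
\end{equation}
for all contractions $a,b\in\widetilde B$. So the $V_n$ are basic neighborhoods of zero for a group topology on $B$, the \emph{Cuntz topology}. It does not depend on the choice of $(s_n)$. By (C2), $x\in V_n$ implies $\cu{(|x|-2^{-n})_+}\le s_n$.

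The topology is Hausdorff. Indeed, if $x\in\bigcap_nV_n$ and $\|x\|>2\ep>0$, then for large $n$ we have $2s_n\le\cu{(|x|-2\ep)_+}\ll\cu{(|x|-\ep)_+}\le s_n$, contrary to (C4).

By (\ref{eV}), the bounded sequences which tend to zero in this topology form a closed ideal of $\ell^\infty(B)$ containing $c_0(B)$. Let $N_B$ be its image in $B_\infty$, put $M_B=B_\infty/N_B$, and let $\pi:B_\infty\to M_B$ be the quotient map. The bounded Cauchy sequences form a $C^*$-subalgebra of $\ell^\infty(B)$. Its image in $M_B$ is the \emph{Cuntz completion} $\wh B$. Thus $B\subset\wh B\subset M_B$. Denote by $\rho_B:K_0(B)\to K_0(\wh B)$ the map induced by the inclusion. The Cuntz topology of $M_r(B)$ is that of entrywise convergence, so $\wh{M_r(B)}=M_r(\wh B)$.

If $A$ is not stable and $A\otimes\K$ is admissible, we write $\wh A$ and $\rho_A$ for $\wh{A\otimes\K}$ and $\rho_{A\otimes \K}$.
\end{df}

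\begin{NN}\label{Dhat}
Let $R_n\subset M_B$ consist of the classes of bounded sequences $(y_k)$ with $\cu{y_k}\le s_n$ for all $k$. Put
$$
\wh V_n=\{x\in\wh B:{\rm dist}(x,R_n)<2^{-n}\}.
$$
These sets are open in norm and satisfy (\ref{eV}), so they define a topology on $\wh B$. Let $(x_k)$ represent $x\in\wh B$. If $x_k\in V_{n+1}$ for large $k$, then $x\in\wh V_n$. If $x\in\wh V_{n+1}$, then $(x_k)$ is the sum of a sequence in $V_{n+1}$ and a sequence tending to zero, so $x_k\in V_n$ for large $k$.

Consequently the topology of $\wh B$ is Hausdorff, it extends that of $B$, and $x_k\to x$. One may choose $\|x_k\|\le\|x\|$. So the unit ball of $B$ is dense in that of $\wh B$, and bounded Cauchy sequences in $\wh B$ converge. It also follows that
\begin{equation}\label{eM}
M_B=\ell^\infty(\wh B)/\{\text{bounded sequences tending to zero in }\wh B\},
\end{equation}
where $\wh B\subset M_B$ corresponds to the constant sequences. In particular, products and continuous functional calculus respect limits of bounded sequences.
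\end{NN}

\begin{df}
An \emph{isomorphism of completions} is a $*$-isomorphism $\theta:\wh A\to\wh B$ which restricts to a homeomorphism of the unit balls for these topologies. If $A$ and $B$ are admissible, then by (\ref{eM}) it extends to an isomorphism $M_A\to M_B$.
\end{df}

\begin{rem}\label{Rtr}
Let $A$ be unital and exact with strict comparison, and let $A\otimes\K$ be admissible. For a contraction $x\in A$ and a tracial state $\tau$,
$$
\ep^2d_\tau((|x|-\ep)_+)\le\tau(x^*x)\le\ep^2+d_\tau((|x|-\ep)_+).
$$
So a bounded sequence in $A$ tends to zero if and only if $\sup_\tau\tau(x_k^*x_k)\to0$. Hence $1_A\wh A1_A$ is the uniform tracial completion of Ozawa \cite{Oz}. This will not be used below.
\end{rem}

\begin{NN}\label{KK}
Let $C$ be separable and nuclear. For an arbitrary \CA\ $D$, the group $KK(C,D)$ is the direct limit of the groups $KK(C,D_0)$ over separable subalgebras $D_0\subset D$ (see Appendix B of \cite{CGSTW}). The functor $KK(C,\cdot)$ is homotopy invariant and has six-term exact sequences for all extensions. If $C$ satisfies the UCT, then the UCT sequence holds for every $D$. In that case a homomorphism which is an isomorphism on $K_*$ is an isomorphism on $KK(C,\cdot)$, and $KK(C,D)={\rm Hom}(K_*(C),K_*(D))$ whenever $K_*(D)$ is divisible.

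If $B$ is stable, the coordinate maps give $K_*(\ell^\infty(B))\cong\prod K_*(B)$ (Section 2.7 of \cite{WY}). Hence, naturally in $B$,
\begin{equation}\label{eprod}
K_*(B_\infty)=\textstyle\prod K_*(B)\big/\bigoplus K_*(B).
\end{equation}
\end{NN}

\begin{NN}\label{Ext}
Let $0\to I\stackrel{j}{\to}E\to C\to0$ be an extension of separable \CA s, where $I$ is stable and $C$ is nuclear and non-unital. Suppose that it is \emph{purely large}: for every $x\in E\setminus I$, the algebra $\overline{xIx^*}$ contains a stable subalgebra which is full in $I$. A \emph{splitting} is a homomorphism $C\to E$ which is a right inverse of the quotient map. We use three known results. Section 5 of \cite{CGSTW} has an account of the notions involved.
\begin{enumerate}
\item[(E1)] The extension absorbs all trivial extensions (\cite{EK}, \cite{Ga1}). So it splits if its class in $KK^1(C,I)$ vanishes, and every splitting is an absorbing representation $C\to M(I)$.
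\item[(E2)] Two splittings $\psi_1,\psi_0$ form a Cuntz pair. Its class $[\psi_1,\psi_0]\in KK(C,I)$ satisfies $j_*[\psi_1,\psi_0]=[\psi_1]-[\psi_0]$. Since $\psi_0$ is absorbing, every element of $KK(C,I)$ equals $[\psi_1,\psi_0]$ for some splitting $\psi_1$ (\cite{Th}, \cite{CGSTW}).
\item[(E3)] If $[\psi_1,\psi_0]=0$, then there are $u_n\in U(1+I)$ with $\|u_n\psi_0(c)u_n^*-\psi_1(c)\|\to0$ for all $c\in C$ (Theorem A of \cite{Sz}).
\end{enumerate}
\end{NN}

\section{Unitaries and projections in the completion}

Throughout this section $B$ is admissible. We show that, after a small perturbation, the part of a unitary lying over a short arc has small Cuntz class. The first lemma adapts the classical Hessenberg reduction of a unitary matrix.

\begin{lem}\label{cyc}
Let $R$ be a unital \CA\ with stable rank one, let $u\in M_n(R)$ be a unitary and let $\ep>0$. There is a unitary $v\in M_n(R)$ with $\|u-v\|<\ep$ such that $(v-\lambda)^*(v-\lambda)+e_{11}$ is invertible for all $\lambda\in\T$.
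\end{lem}

\begin{proof}
A non-invertible positive element has a kernel in some representation. So it suffices to arrange the following: for every unital representation of $R$ on a Hilbert space $H$, no eigenvector of $v$ in $H^n$ has first coordinate zero. We use induction on $n$, the case $n=1$ being trivial.

Let $n\ge2$ and let $\xi$ be the first column of $u$. Perturb the second entry of $\xi$ to an invertible element, call the new column $\eta$, and put $\xi'=\eta(\eta^*\eta)^{-1/2}$. The unitary part of $\xi'\xi^*+(1-\xi'\xi'^*)(1-\xi\xi^*)$ is close to $1$ and carries $\xi$ to $\xi'$. So we may assume that $\xi=(a,c)^t$, where $a\in R$, $c\in R^{n-1}$, and $d=(c^*c)^{1/2}$ is invertible.

By cancellation of projections, $cd^{-1}$ is the first column of a unitary $W\in M_{n-1}(R)$. Conjugation by $1\oplus W$ does not affect the property we want. So we may assume that $\xi=(a,d,0,\ldots,0)^t$. By cancellation again, there is a unitary
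$$
G=\begin{pmatrix}a&\beta\\ d&\gamma\end{pmatrix}\in M_2(R).
$$
Since $a^*a=1-d^2$, we have $\|a\|<1$. Thus $\beta\beta^*=1-aa^*$ is invertible, and so is $\beta$, as $R$ is finite. Now $u=(G\oplus1_{n-2})(1\oplus u_1)$ for a unitary $u_1\in M_{n-1}(R)$. Choose $v_1$ close to $u_1$ by the inductive hypothesis, and put $v=(G\oplus1_{n-2})(1\oplus v_1)$.

Suppose that $v(0,\zeta)=\lambda(0,\zeta)$, where $\zeta\in H^{n-1}$ and $\lambda\in\T$. The first coordinate gives $\beta(v_1\zeta)_1=0$, so $(v_1\zeta)_1=0$. Then $v(0,\zeta)=(0,v_1\zeta)$. Hence $v_1\zeta=\lambda\zeta$ and $\zeta_1=0$, which forces $\zeta=0$.
\end{proof}

For small $\ep>0$, fix a continuous map $g_\ep:\T\to\T$ which is $1$ on $\{|t-1|\le\ep\}$, maps the arc $\{|t-1|\le2\ep\}$ into itself, and is the identity off that arc. Then $|g_\ep(t)-t|\le4\ep$.

\begin{lem}\label{param}
Let $v\in U(1+B)$, $\lambda\in\T\setminus\{1\}$ and $m\ge1$. There are $v'\in U(1+B)$, arbitrarily close to $v$ in norm, and $z\in\widetilde B$ such that $z(v'-\lambda)-1$ lies in $B$ and has Cuntz class at most $s_m$.
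\end{lem}

\begin{proof}
Take $b\in B_+$ with $\cu{b}=s_m$ and put $D=\overline{bBb}$. By Brown's theorem \cite{Br}, we may identify $B$ with $D\otimes\K$ in such a way that $\cu{b\otimes e_{11}}=s_m$. We may assume that $v\in1+M_n(D)$ for some $n$.

Let $3\ep<|\lambda-1|$. Apply \ref{cyc} with $R=\widetilde D$ to obtain a unitary $w\in M_n(\widetilde D)$ within $\ep$ of $v$. The scalar part of $w$ is within $\ep$ of $1$. So $v'=g_\ep(w)$ lies in $1+M_n(D)$, and $\|v'-v\|<5\ep$.

There is $c>0$ with $(w-\lambda)^*(w-\lambda)+e_{11}\ge 2c$. Let $f\in C(\T)_+$ equal $1$ near $\lambda$ and be supported where $|t-\lambda|<\min\{\ep,c^{1/2}\}$. Then $f(v')=f(w)\in M_n(D)$ and
$$
cf(w)^2\le f(w)e_{11}f(w).
$$
Since $e_{11}f(w)^2e_{11}\in D\otimes e_{11}$, it follows that $\cu{f(v')}\le s_m$. Put $z=k(v')$, where $k(t)=(1-f(t))/(t-\lambda)$. Then $z(v'-\lambda)-1=-f(v')$.
\end{proof}

\begin{lem}\label{generic}
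Let $\lambda\in\T\setminus\{1\}$. The unitaries $u$ with the following property are norm dense in $U(1+\wh B)$: whenever $(f_j)$ is a bounded sequence in $C(\T)$ whose supports shrink to $\lambda$, one has $f_j(u)\to0$ in $\wh B$.
\end{lem}

\begin{proof}
Let $G_m$ be the set of $u\in U(1+\wh B)$ such that $z(u-\lambda)-1\in\wh V_m$ for some $z$ in the unitization of $\wh B$. It is open in norm. We claim that it is dense.

Let $u\in U(1+\wh B)$ and $\ep>0$. By stable rank one, $u$ is represented by a bounded sequence of invertible elements $x_k\in1+B$. Since $|x_k|-1\to0$, it is also represented by the unitaries $v_k=x_k|x_k|^{-1}$. Choose $l>m$ with $2^{-l}\le\ep$, and then one of these unitaries, $v$, such that $v^*v_k-1\in V_l$ for all large $k$. For such $k$,
$$
\cu{g_\ep(v^*v_k)-1}\le\cu{(|v^*v_k-1|-2^{-l})_+}\le s_l.
$$
Thus $y=g_\ep(v^*u)$ satisfies $y-1\in R_l$. By \ref{param}, choose $v'$ and $z$ with $\|v'-v\|<\ep$ and $z(v'-\lambda)-1\in R_{m+1}$. Then $\|v'y-u\|<5\ep$ and
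$$
z(v'y-\lambda)-1=\big(z(v'-\lambda)-1\big)+zv'(y-1)\in R_{m+1}+R_l\subset R_m.
$$
This proves the claim.

By Baire's theorem, $\bigcap_mG_m$ is dense. Let $u$ belong to it, and let $z$ witness that $u\in G_m$. We may assume that $\|f_j\|\le1$. In the identity
$$
f_j(u)=z(u-\lambda)f_j(u)-\big(z(u-\lambda)-1\big)f_j(u),
$$
the first term tends to zero in norm and the second lies in $\wh V_m$. As $m$ is arbitrary, $f_j(u)\to0$.
\end{proof}

A tracial analogue of the first assertion below is due to Fu \cite{Fu}. The last step of the proof uses an idea of Zhang \cite{Zh}, in the form of a lemma of Wehrung \cite{We}.

\begin{thm}\label{Khat}
The completion $\wh B$ has real rank zero, $K_1(\wh B)=0$, and $K_0(\wh B)$ is divisible.
\end{thm}

\begin{proof}
Let $u$ be as in \ref{generic} for $\lambda=-1$. Choose continuous functions $F_j:\T\to[-\pi,\pi]$ which agree with the principal argument outside of arcs shrinking to $-1$. Then $(F_j(u))$ is a Cauchy sequence, and its limit $h$ satisfies $e^{ih}=\lim_je^{iF_j(u)}=u$. So exponentials are dense in $U(1+\wh B)$. The same holds for $M_r(B)$, whence $K_1(\wh B)=0$.

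Next let $a\in\wh B$ with $0\le a\le1$, and let $0<t<1/2$. Apply \ref{generic} with $\lambda=e^{it}$ near $e^{ia}$, and take logarithms. We obtain a self-adjoint $a'\in\wh B$, as close to $a$ as we wish, such that $f_j(a')\to0$ for bounded continuous functions $f_j$ with supports shrinking to $t$. Let $F_j:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,t-t/j]$ and to $1$ on $[t+t/j,\infty)$. Then $F_j(a')$ converges to a projection $p\in\wh B$. Fix a continuous $f:\R\to[0,1]$ with $f(0)=0$ and $f=1$ on $[t/2,\infty)$. We have
$$
f(a')p=p\quad\text{and}\quad p(a'-2t)_+=(a'-2t)_+.
$$
If $a'$ is close enough to $a$, then $f(a)pf(a)$ is close to $p$. So $\overline{a\wh Ba}$ contains a projection $p'$ with $\|a-p'a\|<3t$. By \cite{BP}, $\wh B$ has real rank zero.

Consequently $K_0(\wh B)$ is generated by classes of projections, and the Murray--von Neumann semigroup of $\wh B$ has the Riesz refinement property \cite{AP}. Fix $\ell\ge2$. We claim that, for every projection $p\in\wh B$ and every $m$, there is an orthogonal decomposition
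\begin{equation}\label{ediv}
p=q_1+\cdots+q_\ell+r\quad\text{with}\quad q_1\sim\cdots\sim q_\ell\quad\text{and}\quad r\in\wh V_m.
\end{equation}

Let $J$ be the closed ideal of $\wh B$ generated by $B$. Choose $x\in B$ with $p-x\in\wh V_{m+2}$, and then a projection $p'\in pJp$ with $\|(p-p')pxp\|<2^{-m-2}$. Then
$$
p-p'=(p-p')(p-x)p+(p-p')pxp\in\wh V_{m+1}.
$$
Choose $m'$ with $2^{m'-m-1}\ge\ell$, and $b\in B_+$ with $\cu{b}=s_{m'}$. The algebra $\overline{b\wh Bb}$ is full in $J$ and has an approximate unit of projections. So it contains a projection $e$ with $[p']\le n[e]$ for some $n$. Since $e$ is a norm limit of elements of $R_{m'}$, every projection subequivalent to $e$ lies in $\wh V_{m'}$.

In a refinement monoid, an inequality $x\le ny$ gives $y=\sum_{j=0}^ny_j$ with $x=\sum_jjy_j$. To see this by induction, write $x=x'+x''$ with $x'\le(n-1)y$ and $x''\le y$. Let $y=\sum_jy_j$ and $x'=\sum_jjy_j$. Refine to get $y_j=y_j'+y_j''$ with $\sum_jy_j'=x''$. Then $x=\sum_j(j+1)y_j'+\sum_jjy_j''$, as required.

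Apply this to $[p']\le n[e]$ and divide each $j$ by $\ell$ with remainder. We find that $p'$ is the sum of $\ell$ equivalent projections and a projection $r'$ with $[r']\le(\ell-1)[e]$. Then $r'$ is a sum of $\ell-1$ elements of $\wh V_{m'}$, so $r'\in\wh V_{m+1}$. With $r=(p-p')+r'$, this proves (\ref{ediv}).

Now put $r_0=p$, and use (\ref{ediv}) repeatedly to write $r_{m-1}=\sum_iq_{m,i}+r_m$ with $r_m\in\wh V_m$. Let $v_{m,i}$ be a partial isometry from $q_{m,1}$ to $q_{m,i}$. The partial sums of $\sum_mv_{m,i}$ are contractions. They form a Cauchy sequence, because the terms with $m>k$ lie in $r_k\wh B$. The limits $v_i$ are partial isometries with a common initial projection, and $\sum_iv_iv_i^*=p$. So $[p]$ is divisible by $\ell$. The same argument applies to $M_r(B)$, and the theorem follows.
\end{proof}

\section{Lifting homomorphisms}

In this section and the next, $B$ is admissible and $C$ is separable, nuclear and non-unital.

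\begin{df}
A homomorphism $\theta:C\to M_B$ is \emph{large} if, for every non-zero $c\in C_+$, there is a non-zero $b\in B_+$ with $b\precsim\theta(c)$ in $M_B$. Put
$$
E_\theta=\{(c,x)\in C\oplus B_\infty:\theta(c)=\pi(x)\}.
$$
This gives an extension $0\to N_B\to E_\theta\stackrel{q}{\to}C\to0$. Its splittings correspond to the homomorphisms $C\to B_\infty$ which lift $\theta$.
\end{df}

\begin{lem}\label{isolarge}
If $A$ is admissible and $\theta:\wh A\to\wh B$ is an isomorphism of completions, then $\theta|_A$ is large.
\end{lem}

\begin{proof}
Let $a\in A_+$ and $0<\dt<\|a\|$. Choose $b_m\in B_+$ of norm one with $\cu{b_m}=s_m$. Then $b_m\to0$ in $\wh B$, so $\theta^{-1}(b_m)\to0$ in $\wh A$. Fix a large $m$, and let $(x_k)$ be a sequence in $A_+$ which represents $\theta^{-1}(b_m)$. By \ref{Dhat}, $(x_k-1/2)_+\precsim(a-\dt)_+$ for all large $k$. By (C3), $(\theta^{-1}(b_m)-1/2)_+\precsim a$ in $M_A$. Applying the isomorphism $M_A\to M_B$, we get $(b_m-1/2)_+\precsim\theta(a)$.
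\end{proof}

The next lemma is where cancellation replaces strict comparison.

\begin{lem}\label{dom}
Let $\theta$ be large. Then $z\precsim y$ in $E_\theta$ for all $z\in(N_B)_+$ and all positive $y\in E_\theta\setminus N_B$.
\end{lem}

\begin{proof}
Write $y=(c,x)$ with $c\ne0$, and let $(x_k)$ be a positive representative of $x$. Choose a non-zero $b\in B_+$ with $b\precsim\pi(x)$. Choose $\ep>0$ and a non-zero $s\in\Cu(B)$ with $2s\le\cu{(b-2\ep)_+}$. There are $\dt>0$, $t\in B_\infty$ and $w\in N_B$ such that
$$
\|b-t^*(x-\dt)_+t-w\|<\ep.
$$
So, for large $k$, there is $w_k'\in B$ with $\cu{w_k'}\le s$ and $\|b-t_k^*(x_k-\dt)_+t_k-w_k'\|<\ep$. By (C1) and (C2),
$$
s+s\le\cu{(b-2\ep)_+}\ll\cu{(b-\ep)_+}\le\cu{(x_k-\dt)_+}+s.
$$
By (C4), $s\le\cu{(x_k-\dt)_+}$ for all large $k$.

Let $(z_k)$ be a positive representative of $z$, and let $\eta>0$. For large $k$ we have $\cu{(z_k-\eta)_+}\le s$. By (C3), there is $r\in B_\infty$ with $r^*xr=(z-\eta)_+$. Multiplying $r$ on the right by a suitable function of $z$, we may assume that $r\in N_B$. Then $r^*yr=(z-\eta)_+$ in $E_\theta$.
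\end{proof}

\begin{lem}\label{sep}
Let $\theta$ be large. Every separable subset of $E_\theta$ lies in a separable $C^*$-subalgebra $E$ such that $q(E)=C$, the ideal $I=E\cap N_B$ is stable, and $0\to I\to E\to C\to0$ is purely large.
\end{lem}

\begin{proof}
Let $E_1$ be a separable subalgebra which contains the given set, maps onto $C$, and meets $N_B$ non-trivially. Given $E_j$, choose countable dense sets $S_j\subset(E_j)_+$ and $T_j\subset(E_j\cap N_B)_+$ containing those chosen before. By \ref{dom}, there is a separable $E_{j+1}\supset E_j$ in which $z\precsim(x-\ep)_+$ holds whenever $z\in T_j$, $x\in S_j$, $\ep>0$ is rational and $(x-\ep)_+\notin N_B$. Let $E$ be the closure of $\bigcup_jE_j$. Then $\bigcup_jT_j$ is dense in $I_+$.

Let $x\in E_+\setminus I$. Take a rational $\ep$ with $0<2\ep<\|q(x)\|$, and $x'\in\bigcup_jS_j$ with $\|x-x'\|<\ep$. Then $(x'-\ep)_+\notin N_B$ and $(x'-\ep)_+\precsim x$. Hence
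\begin{equation}\label{edom}
z\precsim x\ \text{ in }E\quad\text{for all }z\in I_+\text{ and }x\in E_+\setminus I.
\end{equation}

Fix such an $x$ and put $D=\overline{xIx}$. By (\ref{edom}), $D$ is full in $I$. Let $y,e\in D_+$ with $ey=y$. The element $x_1=(1-e)x(1-e)$ lies in $\overline{xEx}\setminus I$ and is orthogonal to $y$. By (\ref{edom}), for each $\ep>0$ there is $w\in E$ with $w^*w=(y-\ep)_+$ and $ww^*\in\overline{x_1Ex_1}$. Then $w\in D$ and $ww^*\perp w^*w$. By the criterion of Hjelmborg and R\o rdam \cite{HR}, $D$ is stable. So the extension is purely large. Taking $x$ strictly positive in $E$ shows that $I$ is stable.
\end{proof}

\begin{thm}\label{lift}
Let $\theta:C\to M_B$ be large.
\begin{enumerate}
\item[{\rm(1)}] If $\sigma\in KK(C,E_\theta)$ and $q_*\sigma=[{\rm id}_C]$, then $\sigma=[\psi]$ for some splitting $\psi:C\to E_\theta$.
\item[{\rm(2)}] If two splittings $\psi_0,\psi_1$ have the same class in $KK(C,E_\theta)$, then $\psi_1=\Ad u\circ\psi_0$ for some $u\in U(1+N_B)$.
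\end{enumerate}
\end{thm}

\begin{proof}
(1) Choose $E$ and $I$ as in \ref{sep}, so large that $\sigma$ comes from some $\sigma_0\in KK(C,E)$. The class of the extension is, up to sign, the image of $[{\rm id}_C]=q_*\sigma_0$ under the boundary map. So it vanishes, and there is a splitting $\psi_0:C\to E$ by (E1). The element $\sigma_0-[\psi_0]$ comes from $KK(C,I)$. By (E2), there is a splitting with class $\sigma_0$.

(2) Choose $E$ and $I$ as in \ref{sep}, so large that both splittings map into $E$ and have the same class in $KK(C,E)$. Since the extension splits, $KK(C,I)\to KK(C,E)$ is injective. So $[\psi_1,\psi_0]=0$. Let ${\cal F}_1\subset{\cal F}_2\subset\cdots$ be finite sets with dense union in $C$. By (E3), there are $u^{(n)}\in U(1+N_B)$ with
$$
\|u^{(n)}\psi_0(c)u^{(n)*}-\psi_1(c)\|<1/n\quad\text{for all }c\in{\cal F}_n.
$$
Represent $u^{(n)}$ by unitaries $u^{(n)}_k\in U(1+B)$, and fix representatives of the second coordinates of the $\psi_i(c)$. Choose $k_1<k_2<\cdots$ such that, for $k\ge k_n$, one has $u_k^{(n)}-1\in V_n$ and the above inequalities hold in the $k$-th coordinate. Put $u_k=u_k^{(n)}$ for $k_n\le k<k_{n+1}$. The sequence $(u_k)$ represents the required unitary.
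\end{proof}

\section{An existence theorem}

We now produce homomorphisms into $B$ itself. The last part of the proof is Gabe's method of intertwining through reparametrizations \cite{Ga2}, with the Cuntz classes of the unitaries kept under control.

\begin{thm}\label{exist}
Suppose that $C$ satisfies the UCT. Let $\theta:C\to\wh B$ be large, and let $\kappa_i:K_i(C)\to K_i(B)$, $i=0,1$, be homomorphisms with $\rho_B\circ\kappa_0=\theta_{*0}$. Then there is $w\in U(1+\wh B)$ such that $\phi=\Ad w\circ\theta$ maps $C$ into $B$ and $\phi_{*i}=\kappa_i$, $i=0,1$.
\end{thm}

\begin{proof}
Choose $\kappa\in KK(C,B)$ which induces $\kappa_0$ and $\kappa_1$. By \ref{Khat} and \ref{KK}, the image of $\kappa$ in $KK(C,\wh B)$ is $[\theta]$. Define
\begin{align*}
P&=\{(c,f,b)\in C\oplus C([0,1],\wh B)\oplus B: f(0)=\theta(c),\ f(1)=b\},\\
P'&=\{(c,f,x)\in C\oplus C([0,1],M_B)\oplus B_\infty: f(0)=\theta(c),\ f(1)=\pi(x)\}.
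\end{align*}
Thus $P\subset P'$. There is an exact Mayer--Vietoris sequence
$$
KK(C,P)\to KK(C,C)\oplus KK(C,B)\to KK(C,\wh B),
$$
whose last map is the difference of the two induced maps. So some $\sigma_0\in KK(C,P)$ maps to $([{\rm id}_C],\kappa)$.

Embed $E_\theta$ in $P'$ by means of constant paths. The kernel of $P'\to C$ is the mapping cone of $\pi$. It contains $N_B$ as an ideal, with contractible quotient $C_0((0,1],M_B)$. So the embedding is an isomorphism on $KK(C,\cdot)$. Let $\sigma\in KK(C,E_\theta)$ correspond to the image of $\sigma_0$. Its images in $KK(C,C)$ and $KK(C,B_\infty)$ are $[{\rm id}_C]$ and $(\imath_B)_*\kappa$. By \ref{lift}(1), $\sigma$ is the class of a splitting $c\mapsto(c,\psi(c))$. By the Choi--Effros theorem, $\psi:C\to B_\infty$ is represented by contractive completely positive maps $\psi_k:C\to B$.

Let $r:\N\to\N$ tend to infinity. The map $r^*(x_k)=(x_{r(k)})$ defines endomorphisms of $B_\infty$ and of $M_B$. The latter fixes $\wh B$ pointwise, because the elements of $\wh B$ are Cauchy sequences. So $r^*$ acts on $P'$, preserves $E_\theta$, and fixes $P$ pointwise. Therefore it fixes $\sigma$. By \ref{lift}(2), $r^*\circ\psi$ is conjugate to $\psi$ by a unitary in $U(1+N_B)$.

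Let ${\cal F}_m$ be increasing finite sets with dense union in $C$. We claim that for each $m$ there is $k_m$ such that, for all $k,l\ge k_m$, some $u\in U(1+B)$ satisfies
$$
u-1\in V_m\quad\text{and}\quad\|u\psi_l(c)u^*-\psi_k(c)\|<2^{-m}\ \text{ for all }c\in{\cal F}_m.
$$
Otherwise there would be a sequence of pairs $(r(j),r'(j))$, both tending to infinity, for which no such $u$ exists. This is impossible, since $r^*\circ\psi$ and $r'^*\circ\psi$ are conjugate by a unitary in $U(1+N_B)$.

We may assume that $k_m$ increases. Let $u_m$ be given by the claim for $k=k_m$ and $l=k_{m+1}$, and put $w_m=u_1\cdots u_{m-1}$. Then
$$
\phi(c)=\lim_{m\to\infty}w_m\psi_{k_m}(c)w_m^*
$$
exists in norm for all $c\in C$, and defines a homomorphism $\phi:C\to B$. Since $w_{m+1}-w_m\in V_m$, the sequence $(w_m-1)$ is Cauchy. So $(w_m)$ defines a unitary $w\in U(1+\wh B)$.

With $r(m)=k_m$, the map $\imath_B\circ\phi$ is conjugate to $r^*\circ\psi$ by the sequence $(w_m)$. Applying $\pi$ gives $\phi=\Ad w\circ\theta$. Passing to $K$-theory gives $(\imath_B)_{*i}\circ\phi_{*i}=(\imath_B)_{*i}\circ\kappa_i$. By (\ref{eprod}), $(\imath_B)_{*i}$ is injective. So $\phi_{*i}=\kappa_i$.
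\end{proof}

\section{The main isomorphism theorem}

\begin{lem}\label{rigid}
Let $A$ and $B$ be admissible nuclear \CA s which satisfy the UCT. Suppose that a homomorphism $\phi:A\to B$ is an isomorphism on $K_*$ and extends to an isomorphism of completions $\wh\phi$. Then $\phi$ is approximately unitarily equivalent to an isomorphism.
\end{lem}

\begin{proof}
The map $\phi_\infty:A_\infty\to B_\infty$ sends $N_A$ into $N_B$ and induces an isomorphism $M_A\to M_B$. By (\ref{eprod}), it is an isomorphism on $K_*$. By the five lemma, so is its restriction $N_A\to N_B$.

Let $\theta:B\to\wh A$ be the restriction of $\wh\phi^{-1}$, and let $E=E_\theta\subset B\oplus A_\infty$. Let $E'\subset B\oplus B_\infty$ be the extension associated with the inclusion $B\to\wh B$. Both homomorphisms are large, by \ref{isolarge}. The map $\Gamma={\rm id}_B\oplus\phi_\infty:E\to E'$ is an isomorphism on $K_*$, again by the five lemma. Hence it is an isomorphism on $KK(A,\cdot)$ and on $KK(B,\cdot)$.

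The extension $E'$ has the splitting $j_B(b)=(b,\imath_B(b))$. By \ref{lift}(1), $E$ has a splitting $\Psi(b)=(b,\psi(b))$ whose class is $\Gamma_*^{-1}[j_B]$. By \ref{lift}(2), there is $u\in U(1+N_B)$ such that
\begin{equation}\label{er1}
\phi_\infty\circ\psi=\Ad u\circ\imath_B.
\end{equation}

Define $j_A:A\to E$ by $j_A(a)=(\phi(a),\imath_A(a))$. Since $\Gamma\circ j_A=j_B\circ\phi$, the maps $j_A$ and $\Psi\circ\phi$ have the same class in $KK(A,E)$. Both take values in $E''=q^{-1}(\phi(A))$. If $\phi(A)$ is identified with $A$, then $E''$ is the extension associated with the inclusion $A\to\wh A$, and both maps are splittings of it. Their difference in $KK(A,E'')$ comes from $KK(A,N_A)$. The map $KK(A,N_A)\to KK(A,E)$ is injective, because $E$ splits. So this difference vanishes. By \ref{lift}(2), there is $v\in U(1+N_A)$ such that
\begin{equation}\label{er2}
\psi\circ\phi=\Ad v\circ\imath_A.
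\end{equation}

Represent $\phi_\infty(v)^*u$ by unitaries $z_k\in\widetilde B$. By (\ref{er1}) and (\ref{er2}),
$$
\lim_{k\to\infty}{\rm dist}(z_kbz_k^*,\phi(A))=0\quad\text{and}\quad\lim_{k\to\infty}\|[z_k,\phi(a)]\|=0
$$
for all $b\in B$ and $a\in A$. Also $\phi$ is injective. These are the hypotheses of the one-sided intertwining argument (Proposition 2.3.5 of \cite{Ro}), whose conclusion is the assertion of the lemma.
\end{proof}

\begin{thm}\label{MT}
Let $A$ and $B$ be separable simple stable non-elementary nuclear \CA s with stable rank one which satisfy the UCT. Let $\theta:\wh A\to\wh B$ be an isomorphism of completions, and let $\kappa_i:K_i(A)\to K_i(B)$, $i=0,1$, be group isomorphisms such that
$$
\theta_{*0}\circ\rho_A=\rho_B\circ\kappa_0.
$$
Then there is an isomorphism $\Phi:A\to B$ with $\Phi_{*i}=\kappa_i$, $i=0,1$, which is approximately unitarily equivalent to $\theta|_A$ as a map into $\wh B$. Conversely, every isomorphism $A\to B$ induces such a triple $(\theta,\kappa_0,\kappa_1)$.
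\end{thm}

\begin{proof}
By \ref{isolarge} and \ref{exist}, there is $w\in U(1+\wh B)$ such that $\phi=\Ad w\circ\theta|_A$ maps $A$ into $B$ and induces $\kappa_0$ and $\kappa_1$. It extends to the isomorphism of completions $\Ad w\circ\theta$. Now apply \ref{rigid}. The converse is clear.
\end{proof}

\begin{cor}\label{MTu}
Let $A$ and $B$ be unital separable simple infinite dimensional nuclear \CA s with stable rank one which satisfy the UCT. Let $(\theta,\kappa_0,\kappa_1)$ be as in \ref{MT}, and suppose that $\kappa_0([1_A])=[1_B]$. Then there is an isomorphism $A\to B$ which induces $\kappa_0$ and $\kappa_1$. In particular, every automorphism of the group $K_1(A)$ is induced by an automorphism of $A$.
\end{cor}

\begin{proof}
Let $\Phi:A\otimes\K\to B\otimes\K$ be given by \ref{MT}. By cancellation, $\Phi(1_A)$ is equivalent to $1_B$. Restrict $\Phi$ to $A$ and conjugate by a partial isometry implementing this equivalence. For the last assertion, take $\theta$ and $\kappa_0$ to be identity maps.
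\end{proof}

\section{Minimal homeomorphisms}

The conditions in the following lemma are satisfied by large subalgebras in the sense of Phillips \cite{Ph2}.

\begin{lem}\label{large}
Let $A\subset B$ be a unital inclusion of separable simple infinite dimensional \CA s with stable rank one. Suppose that
\begin{enumerate}
\item[{\rm(L1)}] for every non-zero $b\in B_+$ there is a non-zero $a\in A_+$ with $a\precsim b$ in $B$;
\item[{\rm(L2)}] for every finite ${\cal F}\subset B$, every $\ep>0$ and every non-zero $a\in A_+$, there is a positive contraction $g\in A$ with $g\precsim a$ in $A$ and ${\rm dist}((1-g)b,A)<\ep$ for all $b\in{\cal F}$.
\end{enumerate}
Then the inclusion extends to an isomorphism of completions $\wh A\to\wh B$.
\end{lem}

\begin{proof}
Both conditions pass to $A\otimes\K\subset B\otimes\K$. For (L2), use $g\otimes1_r$, where $r\cu{g}$ is small enough. So we replace $A$ and $B$ by their stabilizations, and use superscripts to distinguish their $s_n$ and $V_n$.

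The inclusion is continuous, by (L1). The unit ball of $A$ is dense in that of $B$, by (L2) and the identity $b=(1-g)b+gb$. It remains to show that for each $n$ there is $m$ with $A\cap V_m^B\subset V_n^A$.

Let $a\in A_+$ have class $s_{n+2}^A$, and choose $m\ge n$ with $s_m^B\le\cu{a}$ in $\Cu(B)$. Let $x\in A\cap V_m^B$. Then $\|x-cad\|<2^{-n}$ for some $c,d\in B$. Apply (L2) to $\{c,d^*\}$ with a sufficiently small tolerance. We get a positive contraction $g\in A$ with $\cu{g}\le s_{n+2}^A$, and $c',d'\in A$, such that
$$
\|(1-g)x(1-g)-c'ad'\|<2^{-n}.
$$
So $x$ is within $2^{-n}$ of $c'ad'+gx+(1-g)xg$. The class of this element in $\Cu(A)$ is at most $3s_{n+2}^A\le s_n^A$.
\end{proof}

\begin{NN}\label{known}
Let $h$ be a minimal homeomorphism of an infinite compact metric space $X$. Let $A=C(X)\rtimes_h\Z$, with canonical unitary $u$, so that $ufu^*=f\circ h^{-1}$. This algebra is simple and nuclear, and satisfies the UCT. For $y\in X$, let $A_y$ be the subalgebra generated by $C(X)$ and $uC_0(X\setminus\{y\})$. The following facts are known.
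\begin{enumerate}
\item[(O1)] $A_y$ is a simple infinite dimensional inductive limit of recursive subhomogeneous algebras. The inclusion induces an isomorphism on $K_0$ and an exact sequence $0\to K_1(A_y)\to K_1(A)\to\Z\to0$. This is due to Putnam and to Q. Lin and Phillips; see Section 4 of \cite{Ph1}.
\item[(O2)] For every non-zero $a\in A_+$ there is a non-zero $f\in C(X)_+$ with $f\precsim a$. The inclusion $A_y\subset A$ satisfies (L1) and (L2). See Section 7 of \cite{Ph2}.
\item[(O3)] $A_y$ and $A$ have stable rank one (Alboiu and Lutley \cite{AL}).
\end{enumerate}
We also need an elementary cancellation property of $\Z$.
\begin{enumerate}
\item[(G)] If $G_1$ and $G_2$ are subgroups of an abelian group $G$ with $G/G_1\cong G/G_2\cong\Z$, then $G_1\cong G_2$.
\end{enumerate}
Indeed, if one subgroup contains the other, they are equal. Otherwise each $G_i/(G_1\cap G_2)$ is a non-zero subgroup of $\Z$, and so $G_i\cong(G_1\cap G_2)\oplus\Z$.
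\end{NN}

\begin{thm}\label{OB}
Let $A$ and $B$ be crossed products by minimal homeomorphisms of infinite compact metric spaces $X$ and $Y$, and let $x\in X$ and $y\in Y$. Then $A\cong B$ if and only if $A_x\cong B_y$.
\end{thm}

\begin{proof}
By \ref{large} and \ref{known}, the inclusion $A_x\subset A$ identifies the completions, the $K_0$-groups, the classes of the units and the maps $\rho$. The same holds for $B_y\subset B$. By (O1) and (G), $K_1(A)\cong K_1(B)$ if and only if $K_1(A_x)\cong K_1(B_y)$. Both implications now follow from \ref{MTu}.
\end{proof}

The subalgebra $A_y$ lacks one copy of $\Z$ in $K_1$. To make up for it, we first enlarge the system by blowing up an orbit. Deeley, Putnam and Strung \cite{DPS} have used such extensions, with orbit breaking, to prescribe $K$-theory.

\begin{thm}\label{ASH}
Let $h$ be a minimal homeomorphism of an infinite compact metric space $X$. Then $A=C(X)\rtimes_h\Z$ is isomorphic to an inductive limit of recursive subhomogeneous \CA s.
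\end{thm}

\begin{proof}
Fix $y\in X$ and let $O$ be its orbit. Since $X$ has no isolated points, there are distinct points $x_j\in X\setminus O$ with $x_j\to y$. By Tietze's theorem, applied to a real function, there is a continuous map $G:X\setminus\{y\}\to\T$ such that $\{G(x_j):j\ge1\}$ is dense in $\T$. Put
$$
X'=\{(x,(t_n))\in X\times\T^\Z: t_n=G(h^n(x))\text{ whenever }h^n(x)\ne y\},
$$
and $h'(x,(t_n))=(h(x),(t_{n+1}))$. Then $X'$ is compact, and $X'\to X$ is a factor map. Its fibers are points over $X\setminus O$ and circles over $O$.

The one-point fibers are dense in $X'$. Indeed, each point over $h^{-n}(y)$ is a limit of the points over a subsequence of $(h^{-n}(x_j))_j$. A non-empty closed invariant subset of $X'$ maps onto $X$, so it contains all one-point fibers. Hence $h'$ is minimal. Put $A'=C(X')\rtimes_{h'}\Z\supset A$. Let $z_n\in C(X')$ be the coordinate function $t_n$, and put $F_N=\{h^{-n}(y):|n|\le N\}$.

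We check the hypotheses of \ref{large} for $A\subset A'$. A non-empty open subset of $X'$ contains a one-point fiber. By compactness, it contains the preimage of a non-empty open subset of $X$. With (O2) for $A'$, this gives (L1).

For (L2), it suffices to consider finite sums $b=\sum_jf_ju^j$, where the $f_j$ are polynomials in $z_n^{\pm1}$, $|n|\le N$, with coefficients in $C(X)$. If $g\in C(X)$ equals $1$ near $F_N$, then $(1-g)b\in A$. Let $a\in A_+$ be non-zero, and choose a non-zero $f\in C(X)_+$ with $f\precsim a$. By minimality, suitable powers of $h$ move the points of $F_N$ to distinct points of $\{f>0\}$. So $g\precsim f$ in $A$ if $g$ is supported close enough to $F_N$. This gives (L2). Thus the inclusion identifies $\wh A$ with $\wh{A'}$.

Next we compute $K$-theory. Let $X_N$ be the image of $X'$ in $X\times\T^{\{-N,\ldots,N\}}$. The space $X$ is obtained from $X_N$ by collapsing the closed subset $F_N\times\T$ onto $F_N$. This gives an exact Mayer--Vietoris sequence
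$$
\cdots\to K^i(X)\to K^i(X_N)\oplus K^i(F_N)\to K^i(F_N\times\T)\to K^{i+1}(X)\to\cdots.
$$
The map $K^0(F_N)\to K^0(F_N\times\T)$ is an isomorphism. The classes $[z_n]$, $|n|\le N$, restrict to a basis of $K^1(F_N\times\T)$, since $z_n$ is the identity on one circle and constant on the others. Letting $N\to\infty$, we obtain
$$
K^0(X')=K^0(X)\quad\text{and}\quad K^1(X')=K^1(X)\oplus\bigoplus_{n\in\Z}\Z[z_n].
$$
On the last summand $h'$ acts by the shift $S$, and $1-S$ is injective with cokernel $\Z$. By naturality of the Pimsner--Voiculescu sequence, $K_0(A)\to K_0(A')$ is an isomorphism, and $K_1(A)\to K_1(A')$ is injective with cokernel $\Z$.

Finally, take any $y'\in X'$ and put $B=A'_{y'}$. By \ref{large} and \ref{known}, the inclusions $A\subset A'\supset B$ give compatible isomorphisms $\wh A\cong\wh B$ and $K_0(A)\cong K_0(B)$, preserving the class of the unit. Both $K_1(A)$ and $K_1(B)$ are subgroups of $K_1(A')$ with quotient $\Z$, so they are isomorphic by (G). By \ref{MTu}, $A\cong B$. The theorem follows from (O1).
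\end{proof}

\begin{NN}\label{GK}
We end with a family of systems modeled on those of \cite{LW} and \cite{GK}. Fix $d\ge1$ and integers $c_n\ge1$ and $k_n\ge2$. Put $q_n=c_n+k_n$ and $p_n=q_1\cdots q_{n-1}$, and suppose that
$$
\mu=d\prod_{n=1}^\infty\frac{c_n}{q_n}>0.
$$
Let $Q_1=[0,1]^d$ and $Q_{n+1}=Q_n^{c_n}$. Let $\lambda_{n,j}:Q_{n+1}\to Q_n$, $0\le j<q_n$, list the $c_n$ coordinate projections and $k_n$ distinct constant maps, the first and the last in the list being constant. Assume that, for each $n$, the constants used at the stages $m\ge n$ have dense image in $Q_n$ under the compositions of coordinate projections.

Let $X$ be the inverse limit of the spaces $X_n=Q_n\times\{0,\ldots,p_n-1\}$ under the maps
$$
X_{n+1}\to X_n,\qquad(b,\,jp_n+i)\mapsto(\lambda_{n,j}(b),\,i)\quad(0\le i<p_n).
$$
Write its points as $(b_n,i_n)_n$. There is exactly one point $y$ with $i_n=p_n-1$ for all $n$, and exactly one point $y^-$ with $i_n=0$ for all $n$. Adding $1$ to $i_n$ for all large $n$ is a homeomorphism $X\setminus\{y\}\to X\setminus\{y^-\}$. It extends to a homeomorphism $h$ of $X$. By the density assumption, every non-empty open set contains a set of the form $\{i_m=i\}$. Every orbit meets each of these sets, so $h$ is minimal.

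The argument of \cite{LW} identifies $\mu$ as the mean dimension of $h$, although this is not needed below.
\end{NN}

\begin{cor}\label{GKc}
Two systems as in \ref{GK}, with the same $d$, have isomorphic crossed products if and only if they have the same supernatural number $\prod_nq_n$ and the same $\mu$.
\end{cor}

\begin{proof}
The algebra $C(X_n)$ and the element $u\chi_{\{i_n\ne p_n-1\}}$ generate a copy of $C(Q_n,M_{p_n})$. These copies increase, and their union is dense in $A_y$. The connecting maps are
$$
f\mapsto{\rm diag}(f\circ\lambda_{n,0},\ldots,f\circ\lambda_{n,q_n-1}).
$$
So $A_y$ is a Villadsen algebra with seed space $[0,1]^d$ in the sense of \cite{ELN}. It is shown there that its radius of comparison is $\mu/2$. It is also shown that two such algebras, with the same seed cube and non-zero radius of comparison, are isomorphic exactly when their radii of comparison and their order-unit $K_0$-groups agree. The order-unit $K_0$-group of $A_y$ is that of the UHF-algebra of type $\prod_nq_n$. Now apply \ref{OB}.
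\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Alboiu and J. Lutley, {\it The stable rank of diagonal ASH algebras and crossed products by minimal homeomorphisms}, M\"unster J. Math. {\bf 15} (2022).

\bibitem{AP} P. Ara and E. Pardo, {\it Refinement monoids with weak comparability and applications to regular rings and $C^*$-algebras}, Proc. Amer. Math. Soc. {\bf 124} (1996).

\bibitem{Br} L. G. Brown, {\it Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. {\bf 71} (1977).

\bibitem{BP} L. G. Brown and G. K. Pedersen, {\it $C^*$-algebras of real rank zero}, J. Funct. Anal. {\bf 99} (1991).

\bibitem{TC} J. Carri\'on, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, {\it Tracially complete $C^*$-algebras}, arXiv:2310.20594.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, {\it Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

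\bibitem{DPS} R. Deeley, I. Putnam and K. Strung, {\it Classifiable $C^*$-algebras from minimal $\Z$-actions and their orbit-breaking subalgebras}, Math. Ann. {\bf 388} (2024).

\bibitem{EK} G. A. Elliott and D. Kucerovsky, {\it An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. {\bf 198} (2001).

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, {\it Remarks on Villadsen algebras}, J. Funct. Anal. {\bf 287} (2024), 110547.

\bibitem{ELN2} G. A. Elliott, C. G. Li and Z. Niu, {\it Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem{EN0} G. A. Elliott and Z. Niu, {\it The $C^*$-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. {\bf 166} (2017).

\bibitem{EN} G. A. Elliott and Z. Niu, {\it Remarks on Villadsen algebras, II: A generalized construction and the comparison radius function}, arXiv:2510.13695.

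\bibitem{Fu} X. Fu, {\it From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, preprint.

\bibitem{FLL} X. Fu, K. Li and H. Lin, {\it Tracial approximate divisibility and stable rank one}, J. London Math. Soc. {\bf 106} (2022).

\bibitem{Ga1} J. Gabe, {\it A note on nonunital absorbing extensions}, Pacific J. Math. {\bf 284} (2016).

\bibitem{Ga2} J. Gabe, {\it A new proof of Kirchberg's ${\cal O}_2$-stable classification}, J. Reine Angew. Math. {\bf 761} (2020).

\bibitem{GK} J. Giol and D. Kerr, {\it Subshifts and perforation}, J. Reine Angew. Math. {\bf 639} (2010).

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, {\it A classification of finite simple amenable ${\cal Z}$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. {\bf 42} (2020).

\bibitem{HR} J. Hjelmborg and M. R\o rdam, {\it On stability of $C^*$-algebras}, J. Funct. Anal. {\bf 155} (1998).

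\bibitem{HW} S. Hua and S. White, {\it Uniqueness for embeddings of nuclear $C^*$-algebras into type II$_1$ factors}, arXiv:2601.08779.

\bibitem{Ln1} H. Lin, {\it Homotopy of unitaries in simple $C^*$-algebras with tracial rank one}, arXiv:0805.0583.

\bibitem{Ln2} H. Lin, {\it Asymptotic unitary equivalence and classification of simple amenable $C^*$-algebras}, Invent. Math. {\bf 183} (2011).

\bibitem{LP} Q. Lin and N. C. Phillips, {\it Direct limit decomposition for $C^*$-algebras of minimal diffeomorphisms}, Adv. Stud. Pure Math. {\bf 38} (2004).

\bibitem{LW} E. Lindenstrauss and B. Weiss, {\it Mean topological dimension}, Israel J. Math. {\bf 115} (2000).

\bibitem{Oz} N. Ozawa, {\it Dixmier approximation and symmetric amenability for $C^*$-algebras}, J. Math. Sci. Univ. Tokyo {\bf 20} (2013).

\bibitem{PT} F. Perera and A. S. Toms, {\it Recasting the Elliott conjecture}, Math. Ann. {\bf 338} (2007).

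\bibitem{Ph1} N. C. Phillips, {\it Cancellation and stable rank for direct limits of recursive subhomogeneous algebras}, Trans. Amer. Math. Soc. {\bf 359} (2007).

\bibitem{Ph2} N. C. Phillips, {\it Large subalgebras}, arXiv:1408.5546.

\bibitem{Ro} M. R\o rdam, {\it Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. {\bf 126}, Springer, 2002.

\bibitem{RW} M. R\o rdam and W. Winter, {\it The Jiang--Su algebra revisited}, J. Reine Angew. Math. {\bf 642} (2010).

\bibitem{Sc1} C. Schafhauser, {\it Subalgebras of simple AF-algebras}, Ann. of Math. {\bf 192} (2020).

\bibitem{Sc2} C. Schafhauser, {\it $KK$-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem{Sz} G. Szab\'o, {\it The uniqueness theorem for Kasparov theory}, arXiv:2601.23029.

\bibitem{Th} K. Thomsen, {\it On absorbing extensions}, Proc. Amer. Math. Soc. {\bf 129} (2001).

\bibitem{To} A. S. Toms, {\it On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. {\bf 167} (2008).

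\bibitem{Vi} J. Villadsen, {\it Simple $C^*$-algebras with perforation}, J. Funct. Anal. {\bf 154} (1998).

\bibitem{We} F. Wehrung, {\it Injective positively ordered monoids I}, J. Pure Appl. Algebra {\bf 83} (1992).

\bibitem{WY} R. Willett and G. Yu, {\it Higher index theory}, Cambridge University Press, 2020.

\bibitem{Zh} S. Zhang, {\it Matricial structure and homotopy type of simple $C^*$-algebras with real rank zero}, J. Operator Theory {\bf 26} (1991).

\end{thebibliography}

\end{document}
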